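\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dm}{\,d\mathsf m}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{On SQG Patches with $H^s$ Regularity, $s>7/4$}
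\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that patches for the surface quasi-geostrophic (SQG) equation are locally well-posed when the boundary is of class $H^s$ with $s>7/4$. The best previous result, due to Chen--Sun \cite{CS}, required $s=2$. For the generalized equation with $0<\beta<2$ we prove the same for $s>\max\{3/2+\beta/4,\,5/4+\beta/2\}$. Uniqueness holds among all weak patch solutions of this regularity, and the solution map is Lipschitz in $L^2$. This Lipschitz property fails for $s<3/2+\beta/4$, so the threshold is sharp for it when $0<\beta\le1$. The main tool is a Strichartz estimate for the tangent angle.
\end{abstract}

\maketitle

\section{Introduction}

The generalized surface quasi-geostrophic equation is
\begin{equation}\label{gsqg}\tag{gSQG}
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\psi,\qquad \psi=|\cdot|^{-\beta}*\theta\qquad\text{in }(0,T)\times\R^2,
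\end{equation}
where $0<\beta<2$ and $(v_1,v_2)^\perp=(-v_2,v_1)$. Up to a constant, $\psi=(-\Delta)^{-1+\beta/2}\theta$. The value $\beta=1$ gives the SQG equation, a model for temperature fronts \cite{CMT}, and the limit $\beta\to0$ corresponds to the 2D Euler equations. A patch is a solution of the form $\theta(t)=\mathbf 1_{\Omega(t)}$. We use the solution concept of \cite{CS}, with $H^s$ in place of $H^2$. Write $\T=\R/2\pi\mathbb Z$ and $\Delta_hf(x)=f(x)-f(x-h)$.

\begin{definition}\label{def}
Let $s>3/2$. An \emph{$H^s$ domain} is the interior of a simple closed curve with a positively oriented constant-speed parametrization $\gamma\in H^s(\T)$. Its arc--chord constant is $F(\gamma)=\sup_{x,\,0<|h|\le\pi}|h|/|\Delta_h\gamma(x)|$. An \emph{$H^s$ patch solution} on $[0,T]$ is a family $\Omega(t)$ of $H^s$ domains such that $\|\gamma(t)\|_{H^s}+F(\gamma(t))$ is bounded, $\mathbf 1_{\Omega(t)}\in C_w([0,T];L^2)$, and
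\begin{equation}\label{weak}
\int_0^T\!\!\int_{\Omega(t)}(\p_t\varphi+u\cdot\nabla\varphi)\,dy\,dt+\int_{\Omega(0)}\varphi(0,y)\,dy=0\qquad\text{for all }\varphi\in C_c^\infty([0,T)\times\R^2).
\end{equation}
\end{definition}

How rough may the boundary be? The scale-invariant exponent is $s=3/2$ for every $\beta$. Local existence in Sobolev spaces goes back to Gancedo \cite{G} for $\beta\le1$ and to Chae--Constantin--C\'ordoba--Gancedo--Wu \cite{CCCGW} for $\beta>1$. Later work reached $H^2$ for $\beta\le1$ and $H^3$ for $\beta>1$; see Table~\ref{tab}. Further uniqueness results are in \cite{CCG,Luo}, and Kiselev--Luo \cite{KL} showed that dispersion causes ill-posedness in $C^{2,\delta}$ and in $W^{2,p}$, $p\neq2$.

For the related problem of fronts that are graphs over $\R$, Ai--Avadanei \cite{AA1,AA2} reached the exponent $(3+\beta)/2$. Their energy estimates are controlled by the square of a norm of $C^{\beta/2}$ type of the slope, and $(3+\beta)/2$ is where Sobolev embedding stops bounding that norm. We know of no existence theory below this exponent, for patches or for fronts.

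\begin{table}[ht]
\centering\footnotesize
\caption{Local theory for \eqref{gsqg} in $H^s$.}\label{tab}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}\hline
Reference&Range&Regularity&Result\\\hline
Gancedo--Patel \cite{GP}&$0<\beta<1$&$s=2$&existence\\
&$1<\beta<2$&$s=3$&existence, uniqueness\\\hline
Gancedo--Nguyen--Patel \cite{GNP}&$\beta=1$&$s>2$&existence, uniqueness\\\hline
Chen--Sun \cite{CS}&$0<\beta<1$&$s=2$&uniqueness\\
&$\beta=1$&$s=2$&existence, uniqueness\\\hline
Ai--Avadanei \cite{AA1,AA2} (fronts)&$\beta\ne1$&$s\ge(3+\beta)/2$&well-posedness\\
&$\beta=1$&$s>2$&well-posedness\\\hline
Theorem \ref{main}&$0<\beta\le1$&$s>3/2+\beta/4$&well-posedness\\
&$1<\beta<2$&$s>5/4+\beta/2$&well-posedness\\\hline
\end{tabular}
\end{table}

We compare nearby domains by writing them as graphs. A \emph{chart} is a smooth embedding $X(a,r)$ of $\T\times[-\frac14,\frac14]$ into $\R^2$, with $\det(X_r,X_a)>0$ and with the curves $X(\cdot,r)$ positively oriented. Let $\Omega_q$ be the interior of $\gamma_q(a)=X(a,q(a))$, and set
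\[
\cU_M=\{q\in H^s(\T):\ \|q\|_{H^s}<M,\ \|q\|_{L^\infty}<\tfrac18\}.
\]
Every $H^s$ domain is $\Omega_q$ with $q\in\cU_M$ for some chart and some $M$.

\begin{theorem}[Local well-posedness]\label{main}
Let $0<\beta<2$ and $s>s_\beta:=\max\{\frac32+\frac\beta4,\frac54+\frac\beta2\}$.
\begin{enumerate}[(i)]
\item Every $H^s$ domain is the initial value of an $H^s$ patch solution on $[0,T]$ whose boundary has a constant-speed parametrization in $C([0,T];H^s)$. The time $T>0$ depends only on $\beta$, $s$ and a bound for $\|\gamma_0\|_{H^s}+F(\gamma_0)$.
\item Two $H^s$ patch solutions with the same initial domain coincide.
\item Given a chart and $M>0$, there are $T,L>0$ such that the solution starting from $\Omega_{q_0}$, $q_0\in\cU_M$, has the form $\Omega_{q(t)}$ on $[0,T]$. The map $q_0\mapsto q$ is continuous from $\cU_M$ to $C([0,T];H^s)$, takes smooth data to smooth solutions, and satisfies
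\begin{equation}\label{lip}
\sup_{0\le t\le T}\|q(t)-\tilde q(t)\|_{L^2}\le L\|q_0-\tilde q_0\|_{L^2}.
\end{equation}
\end{enumerate}
\end{theorem}

For SQG the condition is $s>7/4$, so the curvature need not be a function. The theorem also gives well-posedness in $H^2$ for all $0<\beta<3/2$. Our second result shows that for $\beta\le1$ the exponent $s_\beta$ cannot be lowered, even near the disc.

\begin{theorem}[Sharpness]\label{sharp}
Let $0<\beta<2$, $\frac32<s<\frac32+\frac\beta4$, and $X(a,r)=\sqrt{1+2r}\,(\cos a,\sin a)$. There are no $T,L,M>0$ such that all smooth $q_0\in\cU_M$ generate smooth solutions $\Omega_{q(t)}$ on $[0,T]$ satisfying \eqref{lip}.
\end{theorem}

Theorem \ref{sharp} does not exclude existence, uniqueness or continuous dependence below $\frac32+\frac\beta4$. These questions remain open, as do the endpoint and, for $\beta>1$, the range $\frac32+\frac\beta4\le s\le s_\beta$.

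The proof of Theorem \ref{main} uses dispersion to bound the tangent angle in $L^4_tC^{\beta/2}_x$. The angle solves a dispersive equation with a transport coefficient $b$ that is little better than Lipschitz, whereas a lossless Strichartz estimate would normally need two derivatives. We show that $\p_xb$ is the derivative of a better function along each high-frequency ray, up to acceptable errors. We then build this function into an interaction Morawetz functional.

Several ideas come from earlier work. The angle--length formulation is that of Hou--Lowengrub--Shelley \cite{HLS}. The control norm and the resonance identity behind Section \ref{s:structure} were used for fronts in \cite{AA1,AA2}. Gaining regularity along rays follows Smith--Tataru \cite{ST} and Ai \cite{Ai}. For the free Schr\"odinger equation, the bilinear bound \eqref{goal} is due to Ozawa--Tsutsumi \cite{OT}, and bounds of this kind were derived from interaction identities by Planchon--Vega \cite{PV}. Closest in spirit is the work of Ifrim--Tataru \cite{IT} on small solutions of cubic quasilinear Schr\"odinger equations. They combine Morawetz and Strichartz estimates, prove weak Lipschitz dependence, and identify the self-interaction of one wave packet as the threshold. Uniqueness follows Bressan's semigroup argument \cite{B}, and Theorem \ref{sharp} uses phase decoherence as in Christ--Colliander--Tao \cite{CCT}.

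Section \ref{s:contour} derives the equation for the tangent angle, and Section \ref{s:linear} proves the linear Strichartz estimate. Section \ref{s:apriori} applies it to obtain a priori bounds. Theorems \ref{main} and \ref{sharp} are proved in Sections \ref{s:lwp} and \ref{s:sharp}. Appendix \ref{app} connects weak solutions with the contour equation.

\section{Contour dynamics and the tangent angle}\label{s:contour}

We identify $\R^2$ with $\mathbb C$, write $f'=\p_xf$ and $D=-i\p_x$, and let $\|\cdot\|_p$ be the $L^p$ norm. The letters $J,K,N,\mu$ denote powers of $2$ that are at least $1$. The Littlewood--Paley projection $P_K$ has symbol supported in $K/2\le|\xi|\le2K$, and $P_{\le K}$ includes the mean. Until Section \ref{s:sharp} we fix $s>s_\beta$, an integer $k\ge\max\{9,s+1\}$, and $\delta>0$ with $20\delta<\min\{\beta,2-\beta,s-s_\beta\}$. We put
\[
\beta_*=\min\{\beta,1\},\qquad \alpha=\frac\beta2+\delta,\qquad \sigma=s_\beta-1+3\delta=\frac\beta2+\frac{2-\beta_*}4+3\delta .
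\]
We use freely that composition and inversion of $H^s$ diffeomorphisms of $\T$ are continuous for $s>3/2$ \cite{IKT}, and bounded when the derivatives stay away from zero. This lets us pass between graphs and constant-speed parametrizations.

\subsection{The contour equation}
Let $\cK(x,h)=|\Delta_h\gamma(x)|^{-\beta}$. The contour equation is
\begin{equation}\label{cde}
\gamma_t=\cN(\gamma)+\lambda\gamma',\qquad \cN(\gamma)=\int_\T\Delta_h\gamma'\,\cK\,dh,
\end{equation}
where the scalar $\lambda$ affects only the parametrization. In a chart it becomes
\begin{equation}\label{graph}
q_t=\cV[q]:=\det(\cN(\gamma_q),\gamma_q')/\det(X_r,X_a).
\end{equation}
The next statement is proved in Appendix \ref{app}.

\begin{proposition}\label{equiv}
On the set $\|q\|_\infty<\frac14$, the map $\cV$ is continuous from $H^s$ to $L^2$ and smooth from $C^2$ to $C^0$. If $\Omega(t)$ is an $H^s$ patch solution and $\Omega(t_0)=\Omega_{q_0}$ with $q_0\in H^s$ in this set, then $\Omega(t)=\Omega_{q(t)}$ near $t_0$, where $q\in L^\infty_tH^s\cap C^1_tL^2$ solves \eqref{graph}. Conversely, embedded $C^1_tC^2$ solutions of \eqref{cde} satisfy \eqref{weak}.
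\end{proposition}

We call $H^k$ patch solutions \emph{regular}. The following existence result is in \cite{G} for $\beta\le1$ and in \cite{CCCGW} for $\beta>1$: \emph{every $H^k$ domain generates a regular solution, on a time interval that depends only on a bound for $\|\gamma_0\|_{H^k}+F(\gamma_0)$.}

\subsection{The equation for the angle}
Parametrize a regular solution with constant speed and write
\[
\gamma'=\ell(t)e^{i\vt},\qquad \vt=x+w,\qquad w\text{ periodic}.
\]
For $\tau\in[0,1]$ let $\vt_{x,h}(\tau)=\Delta_{\tau h}\vt(x)$, and define $w_{x,h}$ in the same way. For $f\in C[0,1]$ let $\langle f\rangle=\int_0^1f\,d\tau$ and
\[
Z(f)=\langle e^{-if}\rangle,\qquad \mathsf k=\frac{\operatorname{Re}Z}{|Z|^{\beta+2}},\qquad \mathsf g=1-\mathsf k\cos f(1),\qquad \mathsf r=f(1)-\mathsf k\sin f(1).
\]
Then $\Delta_h\gamma=h\gamma'Z(\vt_{x,h})$. With the odd measure $d\mathsf m=\beta\,dh/(h|h|^\beta)$, set
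\[
G[\vt]=\int_{|h|<\pi}\mathsf g(\vt_{x,h})\dm,\qquad R[\vt]=\int_{|h|<\pi}\mathsf r(\vt_{x,h})\dm+\int_{|h|>\pi}\Delta_hw\dm .
\]
Up to a linear function, $\int_\R(h\xi\mathbf 1_{|h|<\pi}-\sin h\xi)\dm$ equals
\[
\omega(\xi)=\frac{c_\beta}{\beta-1}\,\xi|\xi|^{\beta-1}\quad(\beta\neq1),\qquad \omega(\xi)=2\xi\log|\xi|\quad(\beta=1),
\]
with $c_\beta>0$. In every case $\omega''$ is a positive multiple of $\xi^{\beta-2}$ for $\xi>0$.

\begin{lemma}\label{angle}
After a time-dependent translation in $x$,
\begin{equation}\label{weq}
\ell^\beta w_t=i\omega(D)w+b\,\vt'+R[\vt],
\end{equation}
where $b$ has mean zero and $b'$ is $G[\vt]$ minus its mean. Moreover, $b$ differs from
\[
b_0=\ell^\beta\lambda+\int_{|h|<\pi}\bigl(|Z(\vt_{x,h})|^{-\beta}-1\bigr)|h|^{-\beta}\,dh
\]
by a constant depending only on $\beta$.
\end{lemma}

\begin{proof}
Differentiate $\cN$, write $\gamma''(x-h)=\p_h\Delta_h\gamma'$, and integrate by parts over $\eps<|h|<\pi$:
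\[
\cN'=\lim_{\eps\to0}\Bigl[\gamma''\Bigl(\int\cK\,dh+2\ell^{-\beta}\eps^{1-\beta}\Bigr)+\int\Delta_h\gamma'\,(\p_x+\p_h)\cK\,dh\Bigr].
\]
Let $f=\vt_{x,h}$. Then $\Delta_h\gamma'=\gamma'(1-e^{-if(1)})$. Since $(\p_x+\p_h)\Delta_h\gamma=\gamma'$, we also have $(\p_x+\p_h)\cK\,dh=-\ell^{-\beta}\mathsf k(f)\dm$. Differentiating \eqref{cde} and dividing by $\gamma'$ gives
\[
\ell^{\beta-1}\ell_t=\ell^\beta\lambda'-\int(1-\cos f(1))\,\mathsf k\dm,\qquad
\ell^\beta\vt_t=(b_0+2\pi^{1-\beta})\vt'+\int\bigl(hw'-\Delta_hw+\mathsf r(f)\bigr)\dm,
\]
with integrals over $|h|<\pi$. As $\p_h\cK$ has principal value zero,
\[
b_0'=\ell^\beta\lambda'-\int(\mathsf k-1)\dm=\ell^{\beta-1}\ell_t+G.
\]
Extending the integral of $\Delta_hw$ to $\R$ produces $i\omega(D)w$, the last term of $R$, and a constant multiple of $w'=\vt'-1$. Absorb this multiple into $b$, and translate so that $b$ has mean zero. What remains is an additive constant in \eqref{weq}; we omit it, since the mean of $w$ plays no role below.
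\end{proof}

\subsection{Estimates for the nonlinear terms}\label{s:nonlin}
Write $w_K=P_Kw$, $w^K=P_{\le K}w$ and $\vt^K=x+w^K$. We assume
\begin{equation}\label{H}
\Bigl(\sum_KK^{2\sigma}\|w_K\|_2^2\Bigr)^{1/2}+\ell+F(\gamma)\le M,
\end{equation}
and let implicit constants depend on $M$. Since $M^{-1}\le\ell\le M$, we may take $\int\ell^{-\beta}dt$ as the time variable and drop the factor $\ell^\beta$ from \eqref{weq}. The control quantities are
\[
B=1+\sup_JJ^\alpha\|w_J\|_\infty,\qquad B_K=1+\sup_{J\le K}J^\alpha\|w_J\|_\infty .
\]
Bernstein's inequality and \eqref{H} give
\begin{equation}\label{BK}
B_K^2\ls K^{\beta_*/2-4\delta},\qquad \|\vt^K_{x,h}\|_\infty\ls\min\{1,B_K|h|^\alpha\}\quad(|h|\le\pi).
\end{equation}
The second bound also holds for $\vt$, with $B$ in place of $B_K$.

Along the solution $|Z|\ge M^{-2}$. We replace $|Z|^{-\beta-2}$ by a smooth function of $|Z|^2$ that agrees with it in this range, so that $G$ and $R$ are also defined at $\vt^K$. Call a functional \emph{admissible of order $d$} if it is $O(\|f\|_\infty^d)$ near $0$ and has the form
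\[
\mathsf f(f)=\Phi\bigl(f(1),\langle\varphi_1(f)\rangle,\dots,\langle\varphi_n(f)\rangle\bigr)
\]
with $\Phi$ and $\varphi_j$ smooth. By parity, $\mathsf g$ has order $2$ and $\mathsf r$ has order $3$. Let $\nu=\delta_1+d\tau$. The formulas of Taylor and H\"older give, for bounded $f$ and $\sum1/p_i=1$,
\begin{equation}\label{Df}
|D^j\mathsf f(f)[e_1,\dots,e_j]|\ls\|f\|_\infty^{\max\{d-j,0\}}\prod_i\|e_i\|_{L^{p_i}(\nu)} .
\end{equation}
We also use the standard commutator bound for $P=p(D/K)$ with $p\in C_c^\infty$:
\begin{equation}\label{comm}
\|[P,b\p_x]g\|_r+K^{-1}\|\p_x[P,b\p_x]g\|_r\ls\|b'\|_\infty\|g\|_r\qquad(1\le r\le\infty).
\end{equation}

\begin{lemma}\label{local}
Let $\cD=\p_t-b\p_x$. Then $\|b'\|_\infty\ls B^2$ and $\cD w_N=i\omega(D)w_N+e_N$, where
\[
\|e_N\|_\infty\ls B^3N^{-\alpha},\qquad \|e_N\|_2\ls B^2\epsilon_N,\qquad
\epsilon_N=\sum_{J\le N}\Bigl(\frac JN\Bigr)^k\|w_J\|_2+\sum_{J>N}\Bigl(\frac JN\Bigr)^{\beta/2}\|w_J\|_2 .
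\]
The same holds for the positive-frequency part of $w_N$.
\end{lemma}

\begin{proof}
Since $2\alpha>\beta$, \eqref{Df} gives $\|G\|_\infty\ls B^2$ and $\|R\|_{C^\alpha}\ls B^3$. For $\mathsf f$ of order $d$, \eqref{Df} and the Gagliardo--Nirenberg inequality give
\begin{align*}
\|\mathsf f(\vt_{x,h})-\mathsf f(\vt^N_{x,h})\|_{L^2_x}&\ls(B|h|^\alpha)^{d-1}\sum_{J>N}\min\{1,J|h|\}\|w_J\|_2,\\
\|\p_x^k\mathsf f(\vt^N_{x,h})\|_{L^2_x}&\ls(B|h|^\alpha)^{d-1}\sum_{J\le N}J^k\min\{1,J|h|\}\|w_J\|_2 .
\end{align*}
Integrating in $h$, we find $\|P_NG\|_2\ls BN^{\beta/2}\epsilon_N$ and $\|P_NR\|_2\ls B^2\epsilon_N$. Now let $w^\flat=w^{N/8}$ (the mean of $w$ if $N<8$). Then
\[
e_N=[P_N,b\p_x](w-w^\flat)+P_N\bigl(b\,(1+\p_xw^\flat)\bigr)+P_NR .
\]
Apply \eqref{comm} to the first term. In the second term only frequencies of $b$ comparable to $N$ contribute, and $\|1+\p_xw^\flat\|_\infty\ls BN^{1-\alpha}$. Both bounds for $e_N$ follow.
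\end{proof}

The next lemma trades a derivative of $\vt(x-\tau h)$ for a derivative in $h$.

\begin{lemma}\label{ibp}
Let $\mathsf f$ be admissible of order $d\ge1$ and let $c$ be Lipschitz. Put $f=\vt_{x,h}$ and $e(\tau)=c(\tau h)\vt'(x-\tau h)$. Then
\[
D\mathsf f(f)[e]=c(h)\,\p_h\mathsf f(\vt_{x,h})+O\bigl((|c(0)|/|h|+\|c'\|_\infty)\|f\|_\infty^d\bigr).
\]
The same holds with $\vt^K$ or $w^K$ in place of $\vt$.
\end{lemma}

\begin{proof}
We have $e-c(h)\p_hf=Y\p_\tau f$ with $Y=(c(\tau h)-\tau c(h))/h$. Note that $Y(1)=0$ and $|Y'|\ls|c(0)|/|h|+\|c'\|_\infty$. The form of $\mathsf f$ shows that
\[
D\mathsf f(f)[g]=c_fg(1)+\langle\Psi_f'(f)g\rangle
\]
for a constant $c_f$ and a smooth function $\Psi_f$ with $\Psi_f(0)=0$. By \eqref{Df}, $|\Psi_f'|\ls\|f\|_\infty^{d-1}$ on the range of $f$. Since $f(0)=0$, integration by parts gives $D\mathsf f(f)[Y\p_\tau f]=-\langle Y'\Psi_f(f)\rangle$.
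\end{proof}

\section{A Strichartz estimate with rough transport}\label{s:linear}

Let $N$ be large and $\kappa=N^{\beta_*-2}$. For a function $m$ of frequencies $\xi,\eta\in[N/8,8N]$ and of other variables, we write $m=\cO(Q)$ if $|(N\p_\xi)^j(N\p_\eta)^lm|\le C_{j,l}Q$ for all $j,l$. The functions below are assumed regular enough to justify the computations.

\begin{proposition}\label{strich}
Let $A(t)\ge1$, and let $b(t,x)$ be real with $\|b'\|_\infty\ls A$. Suppose that a real function $\phi(t,x,\xi)$ satisfies
\begin{gather}
\bigl(\p_t-(\omega'(\xi)+b)\p_x\bigr)\phi=b'+r,\qquad r=r_1+\p_xr_2+r_3,\label{ray}\\
N\kappa\,\p_x\phi=\cO(\min\{A,N^{\beta_*/2-\delta}\}),\quad N\kappa\,\p_xr_1=\cO(A^2),\quad N\|r_2\|_\infty+N\kappa^{1/4}\|r_3\|_2\ls A^2,\label{raybd}
\end{gather}
where $r_2,r_3$ do not depend on $\xi$. If $z(t)$ has spectrum in $[N/2,2N]$, $\|z\|_2\le1$, and $\|z_t-i\omega(D)z-bz'\|_2\ls A^2$, then
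\[
\int_0^T\|z\|_\infty^4\,dt\ls N^\delta\kappa^{-1}\Bigl(1+\int_0^TA^2\,dt\Bigr).
\]
\end{proposition}

\begin{proof}
\step{(I) Reductions.}
If $\beta>1$, take $N^{\beta-1}t$ as the new time. This divides $\omega$, $b$, $r$ and the forcing by $N^{\beta-1}$. The hypotheses persist, and the conclusion in the new time implies the stated one. So in all cases $\omega''(\xi)=c\kappa(\xi/N)^{\beta-2}$ with $c>0$. Modify $\omega$ outside $[N/4,4N]$ so that
\begin{equation}\label{om}
\omega(\xi)=\text{affine}+\int_\R\check\omega(a)e^{ia\xi}\,da,\qquad \int_\R|\check\omega(a)||a|^j\,da\ls\kappa N^{2-j}\quad(j\ge0).
\end{equation}
By Bernstein's inequality, the frequencies of $|z|^2$ below $\kappa^{-1/2}$ contribute $O(\kappa^{-1/2})$ to $\|z\|_\infty^2$, and $\|P_\mu|z|^2\|_\infty^2\ls\mu\|P_\mu|z|^2\|_2^2$. It is therefore enough to prove, for $\kappa^{-1/2}\le\mu\le2N$,
\begin{equation}\label{goal}
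\mu\int_0^T\bigl\|P_\mu|z|^2\bigr\|_2^2\,dt\ls N^{\delta/2}\kappa^{-1}\Bigl(1+\int_0^TA^2dt\Bigr).
\end{equation}
Fix $\mu$ and put $\rho=\kappa\mu$, so that $N^{-1}\le\rho\le2$. Let $d$ be the distance between $x,y\in\T$. We call the set $\{d\le\rho\}\subset\T^2$ the \emph{strip}.

\step{(II) A corrected translation.}
For $|h|\le1/\mu$ define
\[
\Theta(t,h,x,y,\xi)=-\xi\int_0^h\bigl(\phi(t,x+a,\xi)-\phi(t,y+a,\xi)\bigr)\,da .
\]
By \eqref{raybd},
\begin{equation}\label{Th}
\mu\Theta,\ \Theta_h=\cO\Bigl(\frac{Ad}\kappa\Bigr),\qquad \Theta_x,\Theta_y=\cO\Bigl(\min\Bigl\{\frac A{\kappa\mu},N^{1-\delta}\Bigr\}\Bigr),\qquad \Theta_{xx},\Theta_{yy},\Theta_{yh}=\cO\Bigl(\frac A\kappa\Bigr).
\end{equation}
For an amplitude $m(h,x,y,\xi,\eta)$ set
\[
V_h[m](x,y)=\sum_{\xi,\eta}m\,e^{i\Theta}e^{i(x+h)\xi-i(y+h)\eta}\,\hat z(\xi)\overline{\hat z(\eta)} .
\]
Amplitudes matter only near $[N/2,2N]$, and we cut them off smoothly. We claim that
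\begin{equation}\label{FIO}
m=\cO(Q)\quad\Longrightarrow\quad\|V_h[m]\|_{L^2(\T^2)}\ls Q,
\end{equation}
with no regularity of $m$ in $x,y$. The same holds if the two copies of $z$ are replaced by any two unit vectors of $L^2$, or $\Theta$ by $\varsigma\Theta$ with $0\le\varsigma\le1$.

A Fourier expansion in $\eta$ reduces \eqref{FIO} to amplitudes independent of $\eta$. For fixed $y$, let $T$ be the operator in $x$ with symbol $me^{i\Theta}$. The kernel of $TT^*$ is a sum over $\xi$ with phase $(x-\tilde x)\xi+\Theta(x,\xi)-\Theta(\tilde x,\xi)$. By \eqref{Th}, the last two terms together are $\cO(N^{1-\delta}|x-\tilde x|)$. Poisson summation and two integrations by parts bound the kernel by $Q^2N(1+N\operatorname{dist}(x,\tilde x))^{-2}$. Schur's test gives \eqref{FIO}.

If $m$ is independent of $\eta$, Cauchy--Schwarz in $\xi$ also gives
\begin{equation}\label{trace}
\|V_h[m]\|_{L^2(\{x-y=\mathrm{const}\})}\ls N^{1/2}\sup|m| .
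\end{equation}

Let $n_0$ be the Fourier transform of an even nonnegative bump function supported in $(-\frac12,\frac12)$. Put
\[
n(c)=\frac c\mu\,n_0\Bigl(\frac c\mu\Bigr)^2=\int\varkappa(h)e^{ihc}\,dh .
\]
Then $\varkappa$ is supported in $|h|\le1/\mu$ and $\|\varkappa\|_1+\mu^{-1}\|\varkappa'\|_1\ls1$. Also $c\,n(c)\ge0$, and $c\,n(c)\gtrsim\mu$ when $\mu/2\le|c|\le2\mu$. Define
\[
U(x,y)=z(x)\overline{z(y)},\qquad V=\int\varkappa\,V_h[1]\,dh,\qquad V_0=\int\varkappa\,U(x+h,y+h)\,dh .
\]
Integration by parts in $h$ gives
\begin{equation}\label{hibp}
\int\varkappa\,V_h[(\xi-\eta)m]\,dh=\int\bigl(i\varkappa'\,V_h[m]+\varkappa\,V_h[i\p_hm-\Theta_hm]\bigr)\,dh .
\end{equation}

\step{(III) The equation for $V$.}
Let $\mathcal H=\omega(D_x)-\omega(-D_y)$ and $\mathcal P=\p_t-i\mathcal H-b(x)\p_x-b(y)\p_y$. Then $\|\mathcal PU\|_2\ls A^2$. We prove that
\begin{equation}\label{PV}
\|\mathcal PV\|_{L^2(\mathrm{strip})}\ls A^2 .
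\end{equation}

First consider $\mathcal H$. By \eqref{om},
\[
\omega(D_x)e^{i\Theta+ix\xi}=e^{i\Theta+ix\xi}\Bigl(\omega(\xi)+\omega'(\xi)\Theta_x+\int\check\omega(a)e^{ia\xi}\bigl(e^{i(\Theta(x+a)-\Theta(x))}-1-ia\Theta_x\bigr)\,da\Bigr).
\]
By \eqref{Th} and $\mu^2\ge\kappa^{-1}$, the factor in the last bracket is $\cO(a^2A^2/\kappa)$, with constants that grow polynomially in $N|a|$. Hence the integral is $\cO(A^2)$. In the same way, $\omega(-D_y)$ produces $\omega(\eta)-\omega'(\eta)\Theta_y+\cO(A^2)$.

Next consider $\p_t$. The forcing contributes $O(A^2)$ by \eqref{FIO}. The term $bz'$ in the second copy of $z$ gives the amplitude $-i\eta b(y+h)$ exactly. We claim that in the first copy it gives $i\xi b(x+h)$, up to $O(A^2)$ in $L^2(\mathrm{strip})$. Split $b=b_1+b_2$ smoothly, so that $b_1$ has frequencies at most $N/(8A)$ and $\|b_2\|_\infty\ls A^2/N$. Then $b_2$ contributes $O(A^2)$. For $b_1$ the error has amplitude
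\[
\xi\sum_j\widehat{b_1'}(j)\,e^{i(x+h)j}\,\frac{e^{i(\Theta(\xi+j)-\Theta(\xi))}-1}{j}.
\]
On the strip $\Theta=\cO(A)$. So for $|j|\le N/(8A)$ the last fraction is $\cO(A/N)$, and so are its derivatives of the form $(NA^{-1}\p_j)^l$. As a multiplier in $j$, it has norm $\cO(A/N)$ on $L^\infty$. The amplitude is thus $\cO(A^2)$, as claimed.

Up to these errors, $\mathcal PV_h[1]=iV_h[m_1+(\xi-\eta)m_2]$, where, with $\delta b(x)=b(x+h)-b(x)$,
\begin{align*}
m_1&=\Theta_t-(\omega'(\xi)+b(x))\Theta_x-(\omega'(\xi)+b(y))\Theta_y+\xi(\delta b(x)-\delta b(y)),\\
m_2&=\frac{\omega'(\xi)-\omega'(\eta)}{\xi-\eta}\,\Theta_y+\delta b(y).
\end{align*}
Equation \eqref{ray} cancels the terms $\delta b$ in $m_1$, leaving
\[
m_1=-\xi\int_0^h\bigl(r(x+a)-r(y+a)\bigr)\,da+\cO\bigl(Nh^2\cdot A\cdot A/(N\kappa)\bigr).
\]
On the strip $|h|d\le\kappa$ and $h^2\le\kappa$, so \eqref{raybd} gives $m_1=\cO(A^2)$. Furthermore $m_2=\cO(A/\mu)$, $\p_hm_2=\cO(A)$, and $\Theta_h=\cO(A\mu)$ on the strip. Now \eqref{hibp} and \eqref{FIO} prove \eqref{PV}.

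\step{(IV) The Morawetz identity.}
Let $\chi$ be a bounded function supported in $[-\rho,\rho]$, with $\chi'=\delta_0+\chi_1$ and $|\chi_1|\ls1/\rho$. Set
\[
I(t)=\iint_{\T^2}\chi(x-y)\,V\,\overline U\,dx\,dy .
\]
Then $|I|\ls1$ by \eqref{FIO}. In $dI/dt$, the transport terms are $O(A)$ after integration by parts, because $b(x)-b(y)$ vanishes on the diagonal and is $O(A\rho)$ on the strip. By \eqref{PV},
\[
\frac{dI}{dt}=\mathcal F(V)+O(A^2),\qquad \mathcal F(V)=i\iint\chi(x-y)\bigl(\mathcal HV\,\overline U-V\,\overline{\mathcal HU}\bigr).
\]
Two modes $e^{i\xi x-i\eta y}$ of $V$ and $e^{i\tilde\xi x-i\tilde\eta y}$ of $U$ interact only if $\xi-\eta=\tilde\xi-\tilde\eta=:c$. Their contribution to $\mathcal F$ is $-c\,q_c(\eta,\tilde\eta)$ times their contribution to $\iint\chi'V\overline U$, where
\[
q_c(\eta,\tilde\eta)=\int_0^1\!\!\int_0^1\omega''\bigl(\eta+\tau c+\tau'(\tilde\eta-\eta)\bigr)\,d\tau\,d\tau' .
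\]
Write $\Sigma=D_x+D_y$. By \eqref{om}, $\mathcal F(V)$ is the average over $\tau,\tau'\in[0,1]$ of
\begin{equation}\label{flux}
\int a^2\check\omega(a)\iint\chi'(x-y)\,(\Sigma V)\bigl(x+(\tau-\tau')a,\,y-(1-\tau)a\bigr)\,\overline{U(x-\tau'a,y)}\,dx\,dy\,da .
\end{equation}

We now replace $V$ by $V_0$. Since $\Theta_x+\Theta_y-\Theta_h=\xi(\phi(x)-\phi(y))$, formula \eqref{hibp} gives
\[
\Sigma(V-V_0)=\int i\varkappa'\bigl(V_h[1]-U(x+h,y+h)\bigr)\,dh+\int\varkappa\,V_h\bigl[\xi(\phi(x)-\phi(y))\bigr]\,dh .
\]
Use $e^{i\Theta}-1=\int_0^1i\Theta e^{i\varsigma\Theta}d\varsigma$ and \eqref{Th}--\eqref{trace}. This shows that $\Sigma(V-V_0)=\kappa^{-1}Ad\,W$, where $\|W\|_2\ls1$ and the traces of $W$ on the lines $x-y=\mathrm{const}$ are $O(N^{1/2})$ in $L^2$. The traces of $U$ obey the same bound. By \eqref{flux},
\[
|\mathcal F(V-V_0)|\ls\frac A\kappa\int a^2|\check\omega(a)|\Bigl(N|a|+\frac{\rho+|a|}\rho\Bigr)da\ls A .
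\]
In $\mathcal F(V_0)$, the part coming from $\chi_1$ is $O(\kappa\rho^{-1}\|\Sigma V_0\|_2)=O(1)$. Only the part coming from $\delta_0$ remains. With $a_c(\eta)=\hat z(\eta+c)\overline{\hat z(\eta)}$, we have shown that
\begin{equation}\label{mor}
\frac{dI}{dt}=-2\pi\sum_cc\,n(c)\,E_c+O(A^2),\qquad E_c=\sum_{\eta,\tilde\eta}q_c(\eta,\tilde\eta)\,a_c(\eta)\overline{a_c(\tilde\eta)} .
\end{equation}

\step{(V) Positivity.}
In $E_c$, the function $\omega''$ is evaluated only on $[N/2,2N]$. There it is a positive constant times $\kappa\int_0^\infty(\lambda+\xi/N)^{-2}\lambda^{\beta-1}d\lambda$. Integrating in $\tau'$ gives the classical Loewner factorization
\[
E_c=C\kappa\int_0^1\!\!\int_0^\infty|g_\tau(\lambda)|^2\lambda^{\beta-1}\,d\lambda\,d\tau\ge0,\qquad g_\tau(\lambda)=\sum_\eta\frac{a_c(\eta)}{\lambda+(\eta+\tau c)/N},\qquad C>0 .
\]
Let $\Lambda=N^{\delta/4}$. Choose $\zeta\in L^2(1,2)$ such that $\int_1^2\zeta(l)l^{-j-1}dl$ is $1$ for $j=0$ and $0$ for $1\le j\le8/\delta$. Expand $g_\tau(\Lambda l)$ in powers of $1/\Lambda$. Since $\sum_\eta|a_c(\eta)|\ls1$,
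\[
\widehat{|z|^2}(c)=\sum_\eta a_c(\eta)=\Lambda\int_1^2\zeta(l)\,g_\tau(\Lambda l)\,dl+O(N^{-2}).
\]
Hence $|\widehat{|z|^2}(c)|^2\ls\Lambda^{2-\beta}\kappa^{-1}E_c+N^{-4}$. Integrating \eqref{mor} in time proves \eqref{goal}.
\end{proof}

\section{A priori estimates}\label{s:apriori}

\subsection{The transport coefficient along rays}\label{s:structure}

\begin{proposition}\label{structure}
For a regular solution satisfying \eqref{H} and for large $N$, there is a real function $\phi$ satisfying \eqref{ray} and \eqref{raybd} with $A=N^{\delta/2}B^2$.
\end{proposition}

\begin{proof}
Let $N_1=N/64$ and $v=\omega'(\xi)$, where $\xi\in[N/8,8N]$. Call a function \emph{harmless} if its $x$-derivative is $\cO(N^{1-\beta_*+\delta}B^4)$; such functions can be put into $r_1$. Note that $\sum_{K\le N}K^{1-\beta}\ls N^{1-\beta_*}\log N$.

\step{(I) Decomposition of $G$.}
The quadratic Taylor term of $\mathsf g$ is
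\[
\mathsf g_2(f)=\tfrac12f(1)^2-\tfrac{\beta+1}2\langle f^2\rangle+\tfrac{\beta+2}2\langle f\rangle^2,
\]
and $\mathsf g-\mathsf g_2$ has order $4$. Let $\chi$ be an even smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Since $\vt_{x,h}=\tau h+w_{x,h}$ and $\mathsf m$ is odd, $G=G_1w+G_2(w,w)+G_3[\vt]$, where
\begin{align*}
G_1w&=2\int\chi\,\mathsf g_2(\tau h,w_{x,h})\dm,\qquad G_2(w,w)=\int_\R\mathsf g_2(w_{x,h})\dm,\\
G_3[\vt]&=\int\chi\,(\mathsf g-\mathsf g_2)(\vt_{x,h})\dm+\int_{|h|<\pi}(1-\chi)\,\mathsf g(\vt_{x,h})\dm-\int_\R(1-\chi)\,\mathsf g_2(w_{x,h})\dm .
\end{align*}
Here $\mathsf g_2(\cdot,\cdot)$ is the polarization. The symbol of $G_1$ is an average over $\tau$ of multiples of $\int\chi|h|^{-\beta}(1-\cos\tau h\eta)\,dh$. It is therefore a symbol of order at most $\beta/2$.

Rescaling $h$ shows that $\int_\R\langle w_{x,h}^2\rangle\dm=(1+\beta)^{-1}\int_\R(\Delta_hw)^2\dm$. So the first two terms of $\mathsf g_2$ cancel in $G_2$. For the third we use the resonance identity
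\[
\int_\R(1-e^{-ih\eta_1})(1-e^{-ih\eta_2})\dm=i\bigl(\omega(\eta_1+\eta_2)-\omega(\eta_1)-\omega(\eta_2)\bigr).
\]
Let $W''=\omega$ with $W(0)=W'(0)=0$. Averaging the identity, we find that $G_2$ has the symbol
\[
g(\eta_1,\eta_2)=\frac{(\beta+2)i}2\Bigl[\frac{W(\eta_1+\eta_2)-W(\eta_1)-W(\eta_2)}{\eta_1\eta_2}-\frac{W'(\eta_1)}{\eta_1}-\frac{W'(\eta_2)}{\eta_2}\Bigr].
\]
It is homogeneous of degree $\beta$, also when $\beta=1$.

\step{(II) Symbol bounds.}
Let $J\le K$. Say that a symbol has \emph{size $Q$} on the block $|\eta_1|\sim K$, $|\eta_2|\sim J$ if, after a smooth cutoff to the block, its kernel $\mathsf K$ satisfies
\[
\iint(1+K|y_1|+J|y_2|)\,|\mathsf K(y_1,y_2)|\,dy_1dy_2\ls Q .
\]
Sizes multiply, and a symbol has size $Q$ if it and its scaled derivatives are $O(Q)$. We claim that
\begin{equation}\label{gsize}
g/(\eta_1+\eta_2)\quad\text{has size}\quad K^{-1}(KJ)^{\beta/2}.
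\end{equation}
By homogeneity, rescale to $K=1$. If $J\ll1$, Taylor expansion of $W(\eta_1+\eta_2)$ in $\eta_2$ shows that $g$ has size $J+J^\beta|\log J|\ls J^{\beta/2}$. Suppose $J\sim1$. The terms other than the one with $W(\eta_1+\eta_2)$ are smooth, and their sum vanishes on $\eta_1+\eta_2=0$ because $W$ is odd. The function $W(\eta)/\eta$ is a multiple of $|\eta|^{1+\beta}$, or of $\eta^2(\log|\eta|+C)$ if $\beta=1$. Its localized Fourier transform is $O(|y|^{-2-\beta})$. This proves \eqref{gsize}.

Next let $K\le N_1$ and $\bar v=(\omega(\eta_1)+\omega(\eta_2))/(\eta_1+\eta_2)$. This is the average of $\omega'$ between $-\eta_2$ and $\eta_1$. Since $\omega'$ is even and increases with the modulus of its argument,
\[
v-\bar v\ge\omega'(N/8)-\omega'(4K)\gtrsim K^{\beta-1}+N^{\beta-1}.
\]
The scaled derivatives of $\bar v$ are $O(K^{\beta-1})$, and those of $v$ are $O(N^{\beta-1})$. Hence $1/(\bar v-v)$ has size $K^{1-\beta}$ and $v/(\bar v-v)$ has size $\log N$. The same is true when $\eta_2=0$, and after applying $(N\p_\xi)^j$. For this reason all the bounds below hold in the sense of $\cO$.

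\step{(III) High frequencies.}
By \eqref{gsize}, the difference between $G_1w+G_2(w,w)$ and the same expression for $w^{N_1}$ is the derivative of a function bounded by
\[
\sum_{K>N_1}\sum_{J\le K}K^{-1}(KJ)^{-\delta}B^2\ls B^2/N.
\]
It can be put into $\p_xr_2$. By \eqref{Df}, $\|G_3[\vt]-G_3[\vt^{N_1}]\|_2\ls B^3N^{-\sigma}$. Since $N\kappa^{1/4}=N^{1/2+\beta_*/4}\le N^\sigma$, this difference can be put into $r_3$. Functions of $t$ alone are harmless. By \eqref{BK}, it remains to find $\phi$ such that
\begin{equation}\label{need}
(\cD-v\p_x)\phi=G[\vt^{N_1}]+\text{harmless},\qquad \p_x\phi=\cO(N^{1-\beta_*+\delta/2}B_N^2).
\end{equation}
We treat the three parts of $G$ in turn. All multipliers used preserve real functions.

\step{(IV) The quadratic and linear parts.}
For $J\le K\le N_1$, let $\cM$ be the bilinear operator on the block with symbol $g/(i(\eta_1+\eta_2)(\bar v-v))$. It has size $(J/K)^{\beta/2}$, so $\|\p_x\cM(w_K,w_J)\|_\infty\ls K^{1-\beta}B_N^2$. By Lemma \ref{local},
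\[
(\cD-v\p_x)\cM(w_K,w_J)=G_2(w_K,w_J)+\cM(e_K,w_J)+\cM(w_K,e_J)+\mathcal C,
\]
where, with $\mathsf K$ the kernel of $\cM$,
\[
\mathcal C=\iint\mathsf K\sum_{i=1,2}\bigl(b(x)-b(x-y_i)\bigr)\,\p_{y_i}\bigl[w_K(x-y_1)w_J(x-y_2)\bigr]\,dy_1dy_2 .
\]
The moments of $\mathsf K$ give $\|\mathcal C'\|_\infty\ls(J/K)^{\beta/2}K\|b'\|_\infty\|w_K\|_\infty\|w_J\|_\infty\ls K^{1-\beta}B^4$. The derivatives of the two terms containing $e$ satisfy the same bound. Summing over the blocks proves \eqref{need} for $G_2$.

For $K\le N_1$ let $\tilde w_K=(i\omega(D)-v\p_x)^{-1}w_K$. By (II), Lemma \ref{local} and \eqref{comm},
\begin{equation}\label{wt}
\begin{gathered}
(\cD-v\p_x)\tilde w_K=w_K+E_K,\qquad |E_K|+K^{-1}|E_K'|\ls B^3K^{-3\beta/2},\\
|\tilde w_K|\ls B_KK^{-3\beta/2},\qquad |v\tilde w_K|\ls BK^{-1-\beta/2}\log N .
\end{gathered}
\end{equation}
The same computation for $G_1\tilde w_K$ costs a factor $K^{\beta/2}$. Thus $\sum_KG_1\tilde w_K$ solves \eqref{need} for $G_1$.

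\step{(V) The remaining part.}
Each of the three terms of $G_3$ has the form $\int\mathsf f(f)\,\mathsf p(h)\,dh$, with $f=\vt_{x,h}$ or $f=w_{x,h}$. Let $a[\vt]$ be the sum of the three integrals $\int D\mathsf f(f)[1]\,\mathsf p\,dh$. The functionals $D\mathsf f(f)[1]$ are admissible, and the one supported near $h=0$ has order $3$. Put $a_K=P_{\le K}a[\vt^K]$. By \eqref{Df}, $\|a[\vt^K]\|_{C^\alpha}\ls B_K^3$, and
\begin{equation}\label{aK}
|a_K|\ls B_K^3,\qquad |a[\vt^{N_1}]-a_K|+K^{-1}|a_K'|\ls B^3K^{-\beta/2}\qquad(K\le N_1).
\end{equation}

We have $\p_x\vt_{x,h}=\vt'(x)-\vt'(x-\tau h)$. Apply Lemma \ref{ibp} with $c=1$ and integrate by parts in $h$:
\[
\bigl|\p_xG_3[\vt^{N_1}]-a[\vt^{N_1}]\,\p_xw^{N_1}\bigr|\ls B^3+\int_{|h|<2}\|\vt^{N_1}_{x,h}\|_\infty^4\frac{dh}{|h|^{2+\beta}}\ls B^4N^{1-\beta_*}\log N .
\]
In the last step we used $\|\vt^{N_1}_{x,h}\|_\infty\ls B\min\{|h|^{\beta/2},N^{1-\beta/2}|h|\}$. With \eqref{aK}, this shows that $G_3[\vt^{N_1}]-\sum_{K\le N_1}a_Kw_K$ is harmless.

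Next we bound $\cD a_K$. We have
\[
\cD(\vt^K_{x,h})=\Delta_{\tau h}(\cD\vt^K)+\bigl(b(x)-b(x-\tau h)\bigr)\,\p_x\vt^K(x-\tau h),
\]
and likewise for $w^K$. By Lemma \ref{local}, the oscillations of $\cD\vt^K$ and $\cD w^K$ are $O(K^{\beta/2}B+B^3)$. To the last term apply Lemma \ref{ibp} with $c(y)=b(x)-b(x-y)$, and integrate by parts in $h$. Since $B_K^2\ls K^{\beta/2}$ and $B_K\le B$,
\[
|\cD a[\vt^K]|\ls B_K^2(K^{\beta/2}B+B^3)+B^2B_K^3\ls K^{\beta/2}B^3 .
\]
By \eqref{comm}, the same bound holds for $\cD a_K$ and $K^{-1}\p_x\cD a_K$. Finally,
\[
(\cD-v\p_x)(a_K\tilde w_K)=a_Kw_K+a_KE_K+(\cD a_K)\tilde w_K-a_K'\,v\tilde w_K .
\]
By \eqref{BK}, \eqref{wt} and \eqref{aK}, the last three terms have derivatives $O(K^{1-\beta}B^4\log N)$, and $|\p_x(a_K\tilde w_K)|\ls K^{1-\beta}B_K^2$. Hence $\sum_{K\le N_1}a_K\tilde w_K$ solves \eqref{need} for $G_3$.
\end{proof}

\subsection{Uniform lifespan}

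\begin{proposition}\label{apriori}
Given $M_0$, there are $T,C,c>0$ such that every $H^k$ domain with $\|\gamma_0\|_{H^s}+F(\gamma_0)\le M_0$ generates a regular solution on $[0,T]$ with
\begin{equation}\label{bounds}
\|\gamma(t)\|_{H^s}+F(\gamma(t))+\|B\|_{L^4(0,T)}\le C,\qquad \|\gamma(t)-\gamma(t')\|_{C^1}\le C|t-t'|^c .
\end{equation}
Its $H^k$ norm is bounded in terms of $M_0$ and $\|\gamma_0\|_{H^k}$. If the initial curves lie in a compact subset of $H^s$, the solutions lie in a compact subset of $C([0,T];H^s)$.
\end{proposition}

\begin{proof}
Choose $M=M(M_0)$ so that \eqref{H} holds initially with $M/2$. Consider a compact time interval $[0,T_1]\subset[0,1]$ on which a regular solution exists and satisfies \eqref{H}.

\step{(I) The control norm.}
Since $\sigma>\beta/2$, we have $\epsilon_N\ls N^{-\sigma}$. By Lemma \ref{local} and Proposition \ref{structure}, Proposition \ref{strich} applies to a fixed multiple of the positive-frequency part of $N^\sigma w_N$. For large $N$ it gives
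\[
N^\alpha\|w_N\|_{L^4_tL^\infty_x}\ls N^{\alpha-\sigma+(2-\beta_*)/4+\delta/2}\bigl(1+\|B\|_{L^4}\bigr)\ls N^{-\delta}\bigl(1+\|B\|_{L^4}\bigr).
\]
Sum over $N>N_0$ and use \eqref{BK} for the other frequencies:
\[
\|B\|_{L^4}\le C(N_0)+CN_0^{-\delta}(1+\|B\|_{L^4}).
\]
The left side is finite because the solution is regular. Taking $N_0=N_0(M)$ large yields $\|B\|_{L^4}\ls1$.

\step{(II) Energy estimates.}
Lemma \ref{local} gives $\frac d{dt}\|w_N\|_2\ls B^2\epsilon_N$. Let $m_N$ be weights with $2^\sigma\le m_{2N}/m_N\le2^{k-1}$. By Schur's test, $\sum m_N^2\epsilon_N^2\ls\sum m_N^2\|w_N\|_2^2$. Since $\int_0^tB^2\ls\sqrt t$, Gronwall's inequality gives
\begin{equation}\label{energy}
\sum_Nm_N^2\|w_N(t)\|_2^2\le e^{C\sqrt t}\sum_Nm_N^2\|w_N(0)\|_2^2 .
\end{equation}
By Lemma \ref{angle}, $\|\gamma_t\|_\infty\ls B^2$, so $\|\gamma(t)-\gamma(t')\|_\infty\ls|t-t'|^{1/2}$. Interpolation with the $H^{\sigma+1}$ bound gives the $C^1$ estimate in \eqref{bounds}, which controls the variation of $\ell$ and $1/F$.

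\step{(III) Conclusion.}
These bounds and \eqref{energy} with $m_N=N^\sigma$ improve \eqref{H} when $T_1\le T(M_0)$. With $m_N=N^{k-1}$, \eqref{energy} shows that the regular solution can be continued. Thus it exists on $[0,T]$, and $m_N=N^{s-1}$ completes \eqref{bounds}.

For a compact set of data there are weights $m_N=c_NN^{s-1}$, with $c_N\uparrow\infty$ and $c_{2N}\le2c_N$, for which the right side of \eqref{energy} is bounded. So the curves $\gamma(t)$ stay in a compact subset of $H^s$. They are equicontinuous in $C^1$, and the Arzel\`a--Ascoli theorem gives the last claim.
\end{proof}

Once $\|B\|_{L^4}$ is bounded, \eqref{energy} can be used with any larger $k$. Hence smooth data give solutions that are smooth on the same interval.

\section{Local well-posedness}\label{s:lwp}

\subsection{The $L^2$ estimate for differences}

\begin{proposition}\label{diff}
Given a chart and $M$, there are $T,L>0$ such that the regular solutions with data in $\cU_M\cap H^k$ are graphs on $[0,T]$ and satisfy \eqref{lip}.
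\end{proposition}

\begin{proof}
By \eqref{bounds}, the solutions remain uniformly transversal graphs for a time depending only on the chart and $M$. Let $q,\tilde q$ be two of them and put $v=\tilde q-q$. Constants $C_*$ may depend on the $H^k$ norms of the data; the other constants may not.

\step{(I) The linearized equation.}
Let $\gamma=X(a,q(t,a))$, with $a=a(t,x)$, be the constant-speed parametrization of the first solution. Set
\[
\gamma^\varsigma=X(a,q+\varsigma v),\qquad Y=\p_\varsigma\gamma^\varsigma|_{\varsigma=0},\qquad \varrho=\det(Y,\gamma').
\]
Then $\|\varrho\|_2$ is comparable to $\|v\|_2$. At $\varsigma=0$ we have
\begin{align*}
\p_\varsigma\det(\gamma^\varsigma_t,\p_x\gamma^\varsigma)&=\varrho_t-\p_x\det(Y,\gamma_t),\\
\p_\varsigma\det(\cN(\gamma^\varsigma),\p_x\gamma^\varsigma)&=\p_x\Bigl(\int_\T\Delta_h\varrho\,\cK\,dh-\det(Y,\cN)\Bigr).
\end{align*}
The first identity is the product rule. For the second, replace $|y|^{-\beta}$ by $(|y|^2+\eps^2)^{-\beta/2}$. Then $u(\gamma)=\cN-\gamma'\int\cK\,dh$, so $\det(\cN,\gamma')=-\p_x[\psi(\gamma)]$. The variation of $\psi(\gamma)$ is $\int\varrho(x-h)\cK\,dh+\det(Y,u(\gamma))$. This gives the identity, and we let $\eps\to0$.

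On the other hand,
\[
\det(\gamma^\varsigma_t-\cN(\gamma^\varsigma),\p_x\gamma^\varsigma)=(q_t+\varsigma v_t-\cV[q+\varsigma v])\det(X_r,X_a)\,\p_xa .
\]
Differentiating at $\varsigma=0$ and using \eqref{cde}, we obtain
\[
\varrho_t=\p_x\Bigl(\lambda\varrho+\int_\T\Delta_h\varrho\,\cK\,dh\Bigr)+Q,\qquad |Q|\ls\bigl|\cV[\tilde q]-\cV[q]-D\cV[q]v\bigr| .
\]
By Proposition \ref{equiv} and interpolation with $H^9$, $\|Q\|_2\le C_*\|v\|_{H^3}^2\le C_*\|v\|_2^{4/3}$.

\step{(II) The energy estimate.}
Symmetrizing in $x$ and $x-h$ as in \cite{G,CS}, we get
\[
\frac12\frac d{dt}\|\varrho\|_2^2=\frac12\int\lambda'\varrho^2\,dx+\frac14\iint|\Delta_h\varrho|^2\,\p_x\cK\,dh\,dx+\int Q\varrho\,dx .
\]
With $f=\vt_{x,h}$, we have $\p_x|\Delta_h\gamma|^2=2\ell^2h\operatorname{Re}\bigl(\overline{Z(f)}(1-e^{-if(1)})\bigr)=O(|h|\,\|f\|_\infty^2)$. Thus $\int\|\p_x\cK\|_\infty dh\ls B^2$, and Lemma \ref{angle} gives $\|\lambda'\|_\infty\ls B^2$. Therefore
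\[
\frac d{dt}\|\varrho\|_2\le CB^2\|\varrho\|_2+C_*\|\varrho\|_2^{4/3}.
\]
By \eqref{bounds}, this proves \eqref{lip}, with $L$ independent of $C_*$, whenever $\|v(0)\|_2$ is small in terms of $C_*$. In particular, regular solutions are unique.

In general, the segment joining $q_0$ to $\tilde q_0$ lies in $\cU_M$ and is bounded in $H^k$. Divide it into sufficiently short pieces and add the resulting estimates.
\end{proof}

\subsection{Comparison with approximate solutions}
The next lemma is the error formula for Lipschitz semigroups from \cite{B}.

\begin{lemma}\label{bressan}
Let $\cU$ be $\cU_M$ or the set of its smooth elements. Suppose that for $q_0\in\cU$ we are given solutions $S_tq_0\in C([0,T];H^s)\cap C^1([0,T];L^2)$ of \eqref{graph} that satisfy \eqref{lip}. Suppose also that, for small $h$, $S_hq_0\in\cU$ and $S_{t+h}q_0=S_tS_hq_0$. If $y\in C^1_tL^2$ takes values in $\cU$ and $\cV[y]\in C_tL^2$, then
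\[
\|y(t)-S_ty(0)\|_2\le L\int_0^t\|y_t-\cV[y]\|_2\,dt'\qquad(0\le t\le T).
\]
\end{lemma}

\begin{proof}
The curve $t'\mapsto S_{t-t'}y(t')$ is continuous in $L^2$ and joins $S_ty(0)$ to $y(t)$. For small $h>0$, its increment between $t'$ and $t'+h$ has norm at most
\[
L\|y(t'+h)-S_hy(t')\|_2=Lh\|y_t(t')-\cV[y(t')]\|_2+o(h).
\]
Integrate this bound on the right Dini derivative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (i), approximate $\gamma_0$ in $H^s$ by smooth constant-speed curves. By Proposition \ref{apriori}, a subsequence of the regular solutions converges in $C([0,T];H^s)$, with bounded arc--chord constants. The velocities $u(y)=-\int|y-\gamma|^{-\beta}\gamma'\,dx$ then converge in $L^1_{\mathrm{loc}}$, uniformly in time. So the limit satisfies \eqref{weak}.

Now fix a chart and $M$, and mollify $q_0\in\cU_M$. By Propositions \ref{apriori} and \ref{diff}, the regular solutions are precompact in $C([0,T];H^s)$ and Cauchy in $C([0,T];L^2)$. Their limit $S_tq_0$ solves \eqref{graph} and satisfies \eqref{lip}. If $q_0^j\to q_0$ in $\cU_M$, these functions and all their mollifications form a precompact set. The same two propositions give $Sq_0^j\to Sq_0$ in $C([0,T];H^s)$. The semigroup property required in Lemma \ref{bressan} holds for regular solutions by uniqueness, and it extends by continuity.

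For (ii), let two $H^s$ patch solutions agree at time $t_0$. By Proposition \ref{equiv}, near $t_0$ both are graphs in one chart, lie in some $\cU_M$, and solve \eqref{graph}. By Lemma \ref{bressan}, both equal $S_{t-t_0}q(t_0)$ shortly after $t_0$. The set of times at which they agree is closed by weak continuity, so they agree throughout. This proves (ii), and with it (iii).
\end{proof}

\section{Failure of Lipschitz dependence}\label{s:sharp}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that such $T,L,M$ exist. Smooth solutions are unique, so Lemma \ref{bressan} applies to the smooth elements of $\cU_M$. We construct approximate solutions that violate its conclusion.

\step{(I) Expansion of the equation.}
In this chart $\det(X_r,X_a)=1$, so $\cV[q]=-\p_a[\psi(\gamma_q)]$. Compare $\Omega_q$ with the centered disc whose boundary passes through $\gamma_q(a)$. With $\mathsf s=2\sin(h/2)$, this gives
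\[
\cV[q]=\p_a\Bigl(\int_{-\pi}^\pi\frac{\Delta_hq}{|\mathsf s|^\beta}\,H\Bigl(q,\Delta_hq,\frac{\Delta_hq}{\mathsf s}\Bigr)dh-c\,(1+2q)^{1-\beta/2}\Bigr),
\]
where
\[
H(q,d,p)=\int_0^1\Bigl(r_0r_\tau+\frac{4\tau^2p^2}{(r_0+r_\tau)^2}\Bigr)^{-\beta/2}d\tau,\qquad r_\tau=\sqrt{1+2q-2\tau d}.
\]
The function $H$ is smooth near $0$, and $H=1-\frac\beta6p^2+O(|q|+|d|+p^4)$. Accordingly, write $\cV[q]=\mathcal Lq+\mathcal C(q)+\mathcal E(q)$, where $\mathcal L$ is the linearization at $0$ and
\[
\mathcal C(q)=-\frac\beta6\,\p_a\int_{-\pi}^\pi(\Delta_hq)^3|\mathsf s|^{-2-\beta}dh .
\]
The function $|\mathsf s|^{-\beta}-|h|^{-\beta}$ is even and absolutely continuous on $[-\pi,\pi]$. After an integration by parts in $h$, the symbol of $\mathcal L$ is therefore $i\omega_0(\xi)+o(1)$ as $|\xi|\to\infty$, where $\omega_0$ is $\omega$ plus a linear function. Note that $3\omega_0(N)-\omega_0(3N)=c_2N^\beta$ with $c_2\neq0$.

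\step{(II) A wave packet.}
Fix $\delta$ with $0<\delta<\min\{1-\frac\beta2,\frac32+\frac\beta4-s\}$, a real nonzero $\chi\in C_c^\infty(\R)$, and $\Lambda>0$. Put
\[
\eps=N^{-1-\beta/2},\qquad \rho=N^{-1+\beta/2+\delta},\qquad \varphi=Na+\omega_0(N)t,\qquad Y=\frac{a+\omega_0'(N)t}\rho,
\]
\[
c_1=\beta\int_\R\frac{(1-\cos h)^2}{|h|^{2+\beta}}dh>0,\qquad c_3=-\frac\beta2\int_\R\frac{(1-e^{-ih})^3}{|h|^{2+\beta}}dh,\qquad \cA_\Lambda(t,Y)=\Lambda\chi e^{-ic_1\Lambda^2\chi^2t}.
\]
Let $y=y_\Lambda$ be the periodization of
\[
2\eps\operatorname{Re}\bigl(\cA_\Lambda e^{i\varphi}+(c_3/c_2)N^{-\beta}\cA_\Lambda^3e^{3i\varphi}\bigr).
\]
Then $\|y\|_{H^s}\ls\eps N^s\rho^{1/2}=N^{s-3/2-\beta/4+\delta/2}\to0$, so $y(t)\in\cU_M$ for large $N$. We claim that
\begin{equation}\label{res}
\sup_{0\le t\le T}\|y_t-\cV[y]\|_2=o(\eps\rho^{1/2})\qquad(N\to\infty).
\end{equation}

Expand $\omega_0$ about $N$ and about $3N$. The errors relative to $\eps\rho^{1/2}$ are $O(N^{\beta-2}\rho^{-2})=O(N^{-2\delta})$ for the first harmonic and $O(N^{-\beta}+(N\rho)^{-1})$ for the third. Since $\p_t\cA_\Lambda=-ic_1|\cA_\Lambda|^2\cA_\Lambda$ at fixed $Y$,
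\[
y_t-\mathcal Ly=2\eps\operatorname{Re}\bigl(-ic_1|\cA_\Lambda|^2\cA_\Lambda e^{i\varphi}+ic_3\cA_\Lambda^3e^{3i\varphi}\bigr)+o(\eps\rho^{1/2})\quad\text{in }L^2 .
\]
The same formula holds for $\mathcal C(y)$. To see this, substitute $h=\tilde h/N$ and use $\eps^2N^{2+\beta}=1$. The $L^2_a$ norm of the integrand, divided by $\eps\rho^{1/2}$, is dominated by $\min\{1,|\tilde h|\}^3|\tilde h|^{-2-\beta}$. For fixed $\tilde h$ the envelope can be frozen, because $N\rho\to\infty$. Dominated convergence and expansion of the cube give the coefficients $c_1$ and $c_3$.

Finally, $\|\Delta_hy\|_p\ls\eps\rho^{1/p}\min\{1,N|h|\}$ for $p=2,\infty$, and each derivative in $a$ costs a factor $N$. Hence
\begin{align*}
\frac{\|\mathcal E(y)\|_2}{\eps\rho^{1/2}}&\ls N\eps+N\int_{-\pi}^\pi\min\{1,N|h|\}\bigl(\eps+\eps^4\min\{N,|h|^{-1}\}^4\bigr)\frac{dh}{|h|^\beta}\\
&\ls\eps N^{\max\{1,\beta\}}\log N+\eps^4N^{4+\beta}\longrightarrow0 .
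\end{align*}
This proves \eqref{res}.

\step{(III) Decoherence.}
For two amplitudes $\Lambda$ and $\Lambda'$, Lemma \ref{bressan}, \eqref{res} and \eqref{lip} give
\[
\|y_\Lambda(T)-y_{\Lambda'}(T)\|_2\le L\|y_\Lambda(0)-y_{\Lambda'}(0)\|_2+o(\eps\rho^{1/2}).
\]
Divide by $\eps\rho^{1/2}$ and let $N\to\infty$. We get $\|\cA_\Lambda(T)-\cA_{\Lambda'}(T)\|_{L^2(\R)}\le L|\Lambda-\Lambda'|\,\|\chi\|_2$. Letting $\Lambda'\to\Lambda$ yields
\[
\|\chi(1-2ic_1T\Lambda^2\chi^2)\|_2\le L\|\chi\|_2,
\]
which is false for large $\Lambda$.
\end{proof}

\appendix
\section{Weak solutions and the contour equation}\label{app}

\begin{proof}[Proof of Proposition \ref{equiv}]
We follow the argument of \cite[Proposition A.1]{CS}, allowing a normal velocity that is only in $L^2$. Choose $s'$ with $\max\{\frac32,\beta\}<s'<\min\{s,2\}$. Since $\|\Delta_h\gamma'\|_2\ls|h|^{s'-1}\|\gamma\|_{H^{s'}}$, the integral defining $\cN$ converges absolutely in $L^2$. It is continuous on embedded $H^{s'}$ curves by dominated convergence. On $C^2$ curves the integrand is $|h|^{1-\beta}$ times a smooth function of $\Delta_h\gamma/h$ and $\Delta_h\gamma'/h$, which gives the smoothness of $\cV$.

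For the kernel $(|y|^2+\eps^2)^{-\beta/2}$, the divergence theorem gives
\begin{equation}\label{fluxid}
\int_\Omega u\cdot\nabla\varphi\,dy=\int_\T\varphi(\gamma)\det(\cN(\gamma),\gamma')\,dx .
\end{equation}
As $\eps\to0$, the velocities converge in $L^1_{\mathrm{loc}}$ and $\cN$ converges in $L^2$. So \eqref{fluxid} holds for $|y|^{-\beta}$. Together with Reynolds' formula, it proves the converse statement.

Let $\Omega(t)$ be an $H^s$ patch solution and let $t_j\to t$. A subsequence of $\gamma(t_j)$ converges in $C^1$ to a regular simple curve. By weak continuity, this curve bounds $\Omega(t)$. Hence near $t_0$ we have $\Omega(t)=\Omega_{q(t)}$, with $q$ continuous in $C^1$ and bounded in $H^s$. Thus $q$ is continuous in $H^{s'}$, and $\cV[q]\in C_tL^2$.

Now test \eqref{weak} with
\[
\varphi(t,X(a,r))=g(t,a)\,\zeta(r)/\det(X_r,X_a),
\]
where $g$ is smooth and supported near $t_0$, and $\zeta\in C_c^\infty(-\frac14,\frac14)$ equals $1$ on an interval containing the range of $q$. By \eqref{fluxid}, this gives $q_t=\cV[q]$ in distributions. Therefore $q\in C^1_tL^2$.
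\end{proof}

\end{document}
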